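\documentclass[a4paper,10pt]{article}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{rem}{Remark}
\newenvironment{remark}{\begin{rem}\em}{\end{rem}}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.}}{\hfill$\boxtimes$\par\medskip}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\A}{\mathcal{A}}

\title{On shortest Hamiltonian alternating cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of computing a shortest Hamiltonian alternating cycle on $n$ red and $n$ blue points in the plane, also known as the Euclidean bipartite traveling salesman problem. The approximation schemes for uncolored points do not apply to it and, to our knowledge, the best approximation ratio has been $2$ since the 1990s. Our main result is a randomized $(1+\varepsilon)$-approximation algorithm that runs in $f(\varepsilon)\,n^{1+o(1)}$ time. More generally, we give an efficient polynomial time approximation scheme whenever the sequence of colors along the cycle is constrained by a fixed finite automaton. We also show that a nearly shortest alternating cycle with at most $n-1$ crossings can be computed in polynomial time; this bound on the crossings is best possible.
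\end{abstract}

\section{Introduction}\label{sec:intro}

Let $S$ be a set of $n$ red and $n$ blue points in the plane. A \emph{Hamiltonian alternating cycle} on $S$ visits every point once, using straight-line edges whose endpoints have different colors. Its \emph{length} is the sum of the Euclidean lengths of its edges, and a \emph{crossing} is a pair of edges whose relative interiors meet. These two parameters give the two natural notions of an optimum cycle.

For points in general position, Kaneko, Kano and Yoshimoto~\cite{KKY} proved that $n-1$ crossings always suffice and are sometimes needed. Claverol, Garc\'{\i}a, Garijo, Seara and Tejel~\cite{CGGST} showed that the cycle can moreover be chosen \emph{$1$-plane}, that is, with no edge crossed twice, and they minimized the number of crossings for points in convex position. In this paper we take up the other parameter:

\vspace{0.1cm}
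\emph{How well can a shortest Hamiltonian alternating cycle be approximated in polynomial time?}
\vspace{0.1cm}

This is the \emph{Euclidean bipartite traveling salesman problem}. It is NP-hard, as one sees by replacing each point of an uncolored instance by a close red--blue pair (see~\cite{BBBN}); for polynomially solvable cases see Garc\'{\i}a and Tejel~\cite{GT}. Anily and Hassin~\cite{AH} obtained the ratio $2.5$, which was lowered to $2$ by Chalasani and Motwani~\cite{CM} and by Frank, Korte, Triesch and Vygen~\cite{FKTV}. These algorithms work in any metric space, and we know of no better ratio in the plane; see Baltz and Srivastav~\cite{BaS}. In contrast, the uncolored problem has the approximation schemes of Arora~\cite{A} and Mitchell~\cite{M}, and a shortest red--blue perfect matching can be $(1+\varepsilon)$-approximated in near-linear time~\cite{SA}.

We give an approximation scheme that also handles other constraints on the colors.

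\begin{definition}
A {\rm pattern} $\A$ is a finite directed multigraph with colored arcs. Its vertices are called {\rm states}, and their set is denoted by $Q$. The pattern is {\rm simple} if no two arcs have the same color. An oriented Hamiltonian cycle on a colored point set {\rm follows} $\A$ if the sequence of colors of its points is the sequence of colors of a closed walk in $\A$.
\end{definition}

Alternating cycles are those that follow a directed $2$-cycle with one red and one blue arc. Longer directed cycles, which are also simple patterns, give the polychromatic traveling salesman problem of Schibler, Suri and Xue~\cite{SSX}; they showed it to be APX-hard in the plane when the number of colors is part of the input. The states $0,\ldots,k$, with red arcs $i\to i+1$ and blue arcs $i+1\to i$, describe a vehicle of capacity $k$ that carries identical objects from the red points to the blue ones. This is the $k$-delivery problem, for which constant ratios are known~\cite{CM,CKR}; a depot is modeled by a point with a color of its own and a loop at state $0$. Finally, by letting the state record the last color, one obtains the cycles with no monochromatic edge on a multicolored set.

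Throughout, the pattern is fixed, $\opt$ is the minimum length of a Hamiltonian cycle that follows it, and such a cycle is assumed to exist. Logarithms are binary, and we use the real RAM with the floor function.

\begin{theorem}\label{the:main}
For every pattern $\A$ there is a randomized algorithm that, given $N$ colored points in the plane and $0<\varepsilon<1$, computes a Hamiltonian cycle following $\A$ with expected length at most $(1+\varepsilon)\opt$. For some function $f$, its running time is
\begin{itemize}
\item[(i)] $f(\varepsilon)\,N^{1+o(1)}$ if $\A$ is simple, and in particular for alternating cycles;
\item[(ii)] $f(\varepsilon)\,N^{c}$ in general, where $c$ depends only on $\A$.
\end{itemize}
The algorithm can be made deterministic at the cost of a factor $O((N/\varepsilon)^2)$ in the running time.
\end{theorem}

For alternating cycles, small length can be combined with the optimal worst-case number of crossings.

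\begin{theorem}\label{the:crossings}
Let $S$ consist of $n\geq 2$ red and $n$ blue points, no three on a line. A Hamiltonian alternating cycle on $S$ with length at most $(1+\varepsilon)\opt$ and at most $n-1$ crossings can be computed deterministically in $f(\varepsilon)\,n^{O(1)}$ time. Moreover, every shortest Hamiltonian alternating cycle on $S$ has at most $n-1$ crossings.
\end{theorem}

Arora's scheme modifies an optimum tour so that it meets each side of each cell of a randomly shifted quadtree only $O(1/\varepsilon)$ times. With colors this is impossible, since a line separating the red points from the blue ones meets all $2n$ edges. We therefore treat separately the two tasks of the cycle, which are to be connected and to transport the surplus of each color. For the first one, $O(1/\varepsilon)$ groups of edges per side suffice, by the argument in~\cite{A}. For the second one, we record an approximation of the whole distribution of the edges along the side, and allow the records of adjacent cells to disagree at the price of a transportation cost. The precision needed is $1/m$, where $m$ is about $\varepsilon^{-1}\log N$. The classical entropy bound for monotone functions~\cite{BiS} achieves it with $O(m)$ bits, which already leads to polynomial time. We show that $o(m)$ bits achieve it on average over all scales, and this gives the almost linear bound.

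The quadtree and the way of charging to its lines are due to Arora~\cite{A}. Rounded counts of tour segments appear in the quasi-polynomial scheme of Das and Mathieu~\cite{DM} for vehicle routing, and approximate descriptions of the flow leaving a cell appear in the transportation algorithm of Andoni et al.~\cite{ANOY}.

Section~\ref{sec:networks} replaces cycles by more flexible objects called networks. Section~\ref{sec:codes} contains the encoding result, and Section~\ref{sec:scheme} the proof of Theorem~\ref{the:main}. Theorem~\ref{the:crossings} is proved in Section~\ref{sec:crossings}, and Section~\ref{sec:open} lists some open problems.

\section{From cycles to networks}\label{sec:networks}

We consider finite directed multigraphs whose vertices are pairs $(x,q)$ with $x\in\mathbb{R}^2$ and $q\in Q$, and which have two kinds of arcs. A \emph{move} goes from $(x,q)$ to $(y,q)$ and has length $|xy|$. A \emph{visit} of an input point $p$ goes from $(p,q)$ to $(p,q')$, where $q\to q'$ is an arc of $\A$ with the color of $p$, and has length zero. A \emph{network} on a set of input points consists of exactly one visit of each of them and any multiset of moves. Input points may share a location. Connectivity always ignores the directions of the arcs.

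For a multiset $M$ of arcs, $\len(M)$ is its total length, and its \emph{excess} $\ex(M)$ is the function that assigns to each vertex its indegree minus its outdegree. A network is \emph{balanced} if its excess is zero. A Hamiltonian cycle following $\A$ gives a connected balanced network of the same length. The converse is as follows.

\begin{lemma}\label{lem:euler}
Suppose that all the visits of a balanced network on $S$ lie in one component. If the network is given by $a$ distinct arcs and their multiplicities, then a Hamiltonian cycle on $S$ that follows $\A$ and is not longer than the network can be computed in $O(a\log a)$ time.
\end{lemma}

\begin{proof}
Let $W$ consist of the visits and one copy of each move of a spanning tree of their component. The other moves form an integer flow with excess $-\ex(W)$. This flow decomposes into closed walks and at most $|W|\leq a$ paths between vertices of $W$. Discard the closed walks and replace each path by a single move. The result is a connected balanced network with at most $2a$ arcs, and the length has not increased. Since moves preserve the state, the visits along an Euler circuit spell a closed walk of $\A$. Joining the points in this order gives the cycle, by the triangle inequality.

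Only the endpoints of the paths are needed. To find them, make the flow acyclic in $O(a\log a)$ time~\cite{ST}, put one token at the start of each path, and push the tokens through the vertices in topological order. Keeping them in balanced trees, this takes $O(a)$ splits and joins.
\end{proof}

A \emph{charge} is an integer-valued function $\nu$ on $\mathbb{R}^2\times Q$ with finite support. Its \emph{total} in state $q$ is $\sum_x\nu(x,q)$. We write $\|\nu\|$ for the minimum length of a multiset of moves with excess $\nu$, which is $\infty$ unless all totals are zero. Clearly $\|-\nu\|=\|\nu\|$ and $\|\nu+\nu'\|\leq\|\nu\|+\|\nu'\|$. Computing $\|\nu\|$ amounts to one transportation problem per state, on the support of $\nu$.

\section{Encoding points on a line}\label{sec:codes}

The \emph{dyadic subintervals} of an interval are those obtained from it by halving repeatedly; the \emph{depth} of one of them is the number of halvings. Let $m=2^w$ for an integer $w\geq 32$. The \emph{grid} of an interval $I$ is the set of points $t_0<\cdots<t_m$ that divide it into $m$ equal parts. For a multiset $X$ of points of $I$, let $\Phi_X(t)$ be the number of its points in $(-\infty,t]$, and put
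$$d_I(X,Y)=\int_I|\Phi_X(t)-\Phi_Y(t)|\,dt+|I|\cdot\bigl||X|-|Y|\bigr|.$$

The next lemma rests on a dichotomy. If a set is almost uniform at a fine scale, then linear interpolation describes it cheaply. If it is far from uniform at many scales, then it is concentrated in few places, and only those have to be described in detail. We quantify this with the Hellinger affinity, as in Kakutani's theorem~\cite{K}; averaging over scales is a familiar device in fractal geometry (see~\cite{HS}).

\begin{lemma}\label{lem:codes}
Given $N$ and $m$, one can assign to every interval $I$ an explicit family of $2^{O(m/w^{1/5})}\log(2N)$ multisets of points of its grid, called {\rm codes} and including the empty one, so that the following holds. Let $X$ be a set of at most $N$ points in an interval of length $2^H$, none of them an endpoint of a dyadic subinterval. Let $e(I)$ be the minimum of $d_I(X\cap I,Y)$ over the codes $Y$ of $I$. Then
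$$\sum_{I}\frac{e(I)}{|I|}\leq \frac{14\,(H+w)}{m}\,|X|,$$
where $I$ ranges over the dyadic subintervals of lengths $1,2,\ldots,2^{H-1}$.
\end{lemma}

\begin{proof}
Let $k\geq 1$ be the largest integer with $2^{4k}\leq w/2$, and set $K=2^k$, $J=w-k$ and $b=2^J$. Thus $m=bK$ and $J\geq w/2\geq K^4\geq kK^3$.

\vspace{0.2cm}
\noindent\emph{The codes.} Choose a power of two $u$ with $1/m\leq u<2N/m$. Choose at most $2b+1$ points of the grid, including $t_0$ and $t_m$, as \emph{breakpoints}, and assign to them nondecreasing values from $\{0,u,\ldots,mu\}$. Let $g$ be the piecewise linear interpolation of these values. The corresponding code is the multiset $Y$ on the grid for which $\Phi_Y(t_i)$ is $g(t_i)$ rounded to the nearest integer (upwards in case of a tie). For each $u$, the number of choices is at most
$$\binom{m+2b+1}{2b+1}^2=2^{O(bk)},\qquad\text{and}\qquad bk=\frac{mk}{K}=O\Bigl(\frac{m\log w}{w^{1/4}}\Bigr)=O\Bigl(\frac{m}{w^{1/5}}\Bigr).$$

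\vspace{0.2cm}
\noindent\emph{The error in one interval.} For a dyadic subinterval $U$, let $\mu(U)=|X\cap U|$ and $\rho(U)=\mu(U)/|U|$. Intervals with $\mu(U)=0$ contribute nothing and are omitted from all sums. If $p_1,\ldots,p_K$ are the fractions of $X\cap U$ lying in the $K$ equal parts of $U$, define
$$\tau(U)=\frac12\sum_{i=1}^K\Bigl|p_i-\frac1K\Bigr|,\qquad h(U)=1-\sum_{i=1}^K\sqrt{p_i/K}=\frac12\sum_{i=1}^K\bigl(\sqrt{p_i}-\sqrt{1/K}\bigr)^2 .$$
The Cauchy--Schwarz inequality gives $\tau(U)^2\leq 2h(U)$.

Fix $I$ and write $\Phi=\Phi_{X\cap I}$. The \emph{blocks} of $I$ are its $b$ subintervals of depth $J$. A block $U$ is \emph{heavy} if $\rho(U)>K\rho(I)$, and \emph{light} otherwise. There are fewer than $b/K$ heavy blocks, so we can take as breakpoints the endpoints of all blocks together with all grid points in heavy blocks. Take $u$ with $\mu(I)/m\leq u<2\mu(I)/m$, and assign to each breakpoint the value of $\Phi$ rounded down to a multiple of $u$.

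At a breakpoint we have $|\Phi-g|\leq u$, and at a grid point of a light block $U$ we have $|\Phi-g|\leq u+\mu(U)\tau(U)$. Since $\Phi$ takes integer values, rounding $g$ at most doubles these errors. Hence the resulting code $Y$ satisfies
$$\int_I|\Phi-\Phi_Y|\leq\frac{|I|}{m}\Bigl(\mu(I)+2mu+2K\sum_{U\text{ light}}\mu(U)\tau(U)\Bigr),$$
where the term $\mu(I)$ accounts for the growth of $\Phi$ between consecutive grid points. Also $|\mu(I)-|Y||\leq 2u$, and therefore
\begin{equation}\label{eq:one}
\frac{e(I)}{|I|}\leq\frac{9\mu(I)}{m}+\frac2b\sum_{U\text{ light}}\mu(U)\tau(U).
\end{equation}

\vspace{0.2cm}
\noindent\emph{The sum over all scales.} A light block $U$ of $I$ is \emph{thin} if some dyadic $V$ with $U\subseteq V\subseteq I$ has $\rho(V)<\rho(I)/K$, and \emph{regular} otherwise. The maximal such intervals $V$ are disjoint, so the thin blocks of $I$ contain at most $\mu(I)/K$ points. As $\tau\leq1$ and $\sum_I\mu(I)=H|X|$, summing over all $I$ gives
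\begin{equation}\label{eq:thin}
\sum_{U\text{ thin}}\mu(U)\tau(U)\leq H|X|/K.
\end{equation}

For a dyadic $V$ and $t\geq0$, let $a_t(V)=\sum_U\sqrt{\rho(V)\mu(U)|U|}$, where $U$ ranges over the subintervals of $V$ of depth $t$. Then $a_0(V)=\mu(V)$, and $a_t(V)$ is nonincreasing in $t$ by the Cauchy--Schwarz inequality. By the definition of $h$,
$$a_t(V)-a_{t+k}(V)=\sum_U\mu(U)h(U)\sqrt{\rho(V)/\rho(U)},$$
with $U$ in the same range. Summing over $t\geq 0$, the left side telescopes, and we obtain
\begin{equation}\label{eq:telescope}
\sum_{U\subseteq V\text{ dyadic}}\mu(U)h(U)\sqrt{\rho(V)/\rho(U)}\leq k\mu(V).
\end{equation}
Now sum~(\ref{eq:telescope}) over all dyadic $V$ of lengths $2^{-J},\ldots,2^{H-1}$; the right sides add up to $k(H+J)|X|$. A regular block $U$ of $I$ occurs on the left for each of the $J+1$ intervals $V$ with $U\subseteq V\subseteq I$, and each of these has $\rho(V)\geq\rho(I)/K\geq\rho(U)/K^2$. Since $U$ determines $I$, it follows that
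$$\sum_{U\text{ regular}}\mu(U)h(U)\leq\frac{kK}{J}(H+J)|X|\leq\frac{(H+J)|X|}{K^2}.$$
Using $\tau^2\leq2h$ and the Cauchy--Schwarz inequality once more,
\begin{equation}\label{eq:regular}
\sum_{U\text{ regular}}\mu(U)\tau(U)\leq\sqrt{H|X|}\,\sqrt{2(H+J)|X|/K^2}\leq\sqrt2\,(H+J)|X|/K.
\end{equation}
Finally, sum~(\ref{eq:one}) over $I$ and insert~(\ref{eq:thin}) and~(\ref{eq:regular}). The lemma follows because $bK=m$ and $9+2+2\sqrt2<14$.
\end{proof}

\section{The approximation scheme}\label{sec:scheme}

It suffices to obtain the ratio $1+O(\varepsilon)$. Let $L$ be the least power of two with $L\geq N/\varepsilon$, where $N\geq2$. Translate and scale so that $[0,L]^2$ is a smallest axis-parallel square containing the input; then $\opt\geq 2L$. Move each point to the center of a unit square of the integer grid in $[0,L]^2$ that contains it. This changes the length of any Hamiltonian cycle by at most $\sqrt2N\leq\varepsilon\opt$. From now on $S$ and $\opt$ refer to the moved points, and we still have $\opt\geq L$.

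Set $H=\log(2L)$ and $r=\lceil1/\varepsilon\rceil$, and let $m=2^w$ for the least integer $w\geq32$ such that
\begin{equation}\label{eq:m}
H+w\leq\varepsilon m.
\end{equation}
Since $H\geq\log(1/\varepsilon)$, we have $m=O(H/\varepsilon)$.

Choose $\alpha,\beta\in\{0,\ldots,L-1\}$ uniformly and independently. The \emph{root} cell is $[-\alpha,2L-\alpha]\times[-\beta,2L-\beta]$. Every cell that contains a point of $S$ and has side length greater than $1$ is divided into four equal \emph{children}. There are $O(NH)$ cells, and each \emph{leaf} is either empty or a unit square with all its points at the center. We write $s(C)$ for the side length of a cell $C$. The \emph{ports} of $C$ are the pairs $(x,q)$, where $q\in Q$ and $x$ is a vertex of the subdivision of $C$ into $m^2$ equal squares.

\subsection{The dynamic program}

\begin{definition}
A {\rm signature} of a cell $C$ is a triple $\sigma=(\nu,Z,\pi)$ such that:
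\begin{itemize}
\item[(i)] $\nu$ is a charge. In each state, it is obtained by adding one code and subtracting one code on each of the four sides of $C$, and then adding an integer at the lower left corner.
\item[(ii)] The totals of $\nu$ lie in $[-N,N]$. If $\A$ is simple, they are required to equal the totals of the excess of the visits of $S\cap C$, which in this case are unique.
\item[(iii)] $Z$ is a list of at most $4r|Q|+1$ ports of $C$, possibly with repetitions, called {\rm terminals}, and $\pi$ is a partition of this list into {\rm classes}.
\end{itemize}
A network on $S\cap C$ {\rm realizes} $\sigma$ if its excess is $\nu$, the terminals of each class lie in one component, and every visit is connected to a terminal. Here a terminal may be an isolated vertex.
\end{definition}

We compute a value $\val(C,\sigma)$ for every cell and signature, from the leaves to the root. A \emph{step} for $(C,\sigma)$ consists of the following choices.
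\begin{itemize}
\item If $C$ is a leaf, a visit for each point of $S\cap C$; let $\nu_0$ be the excess of these visits. Otherwise, a signature $\sigma_i$ for each child $C_i$; let $\nu_0$ be the sum of their charges.
\item A multiset $M$ of at most $25r|Q|$ moves between ports of $C$ or of its children.
\end{itemize}
Consider the graph formed by $M$, the chosen visits, and a clique on each class of each $\sigma_i$. The step is \emph{valid} if, in this graph, each class of $\pi$ lies in one component, and every chosen visit and every terminal of a child is connected to a terminal in $Z$. The \emph{local cost} of the step is
$$\len(M)+\|\nu-\nu_0-\ex(M)\|.$$
We define $\val(C,\sigma)$ as the minimum, over all valid steps, of the local cost plus $\sum_i\val(C_i,\sigma_i)$. The sum is empty for a leaf, and the value is $\infty$ if there is no valid step.

\begin{lemma}\label{lem:sound}
If $\val(C,\sigma)$ is finite, then $\sigma$ is realized by a network of length $\val(C,\sigma)$.
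\end{lemma}

\begin{proof}
Take a step attaining the minimum. Start with its visits or, by induction, with the union of networks realizing the $\sigma_i$. Add $M$ and a shortest multiset of moves with excess $\nu-\nu_0-\ex(M)$. The excess is now $\nu$, and the conditions on connectivity hold because the step is valid.
\end{proof}

Let $\val^*$ be the least value of a signature of the root with $\nu=0$ and exactly one terminal. A network realizing it is balanced and has all its visits in one component. The algorithm outputs the cycle obtained from this network by Lemma~\ref{lem:euler}, whose length is at most $\val^*$.

\subsection{The length of the computed cycle}

\begin{lemma}\label{lem:complete}
The expected value of $\val^*$ is at most $(1+O(\varepsilon))\opt$.
\end{lemma}

\begin{proof}
We derive from an optimum cycle a signature and a valid step for every cell, and then add up the local costs.

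Let $T$ be the network of an optimum cycle, omitting the moves of length zero, which are loops. An \emph{integer line} is a horizontal or vertical line with integer coordinate. Draw each move as a polygonal arc that is at most $1+\varepsilon$ times as long as the segment and meets the same integer lines, crossing each of them once. The intersection points are called \emph{hits}, and each hit has the state of its move. By a small perturbation we may assume that the hits are distinct and that each has an irrational coordinate. The number $\chi$ of hits is at most $\sqrt2\,\opt$, since the endpoints of the moves are centers of unit squares. We also fix an endpoint of one visit, called the \emph{anchor}. None of these choices depends on $\alpha$ or $\beta$.

On each integer line that has hits, dyadic intervals are taken with respect to its intersection with the root. For a cell $C$, let $T_C$ be the part of $T$ inside $C$, and let $\chi(C)$ be the number of hits on its boundary.

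\vspace{0.2cm}
\noindent\emph{The charge of a cell.} The excess $\gamma_C$ of $T_C$ is $+1$ at each hit where $T$ leaves $C$, $-1$ at each hit where it enters $C$, and zero elsewhere. Sort these hits into $8|Q|$ sets according to side, state and direction. Each set has at most $N$ points. Replace each set by a closest code, and let $\err(C)$ be the sum of the $8|Q|$ errors $e(I)$ of Lemma~\ref{lem:codes}. Choose the integers at the corner so that the resulting charge $\nu_C$ has the same totals as $\gamma_C$. These are the totals of the visits in $C$, because moves do not affect totals.

The difference between a set $X$ and a code $Y$ on a side $I$ can be gathered at the last endpoint of $I$ with moves of length $\int_I|\Phi_X-\Phi_Y|$. What remains can be taken to the corner at a cost of at most $\sqrt2|I|$ per unit. Thus
\begin{equation}\label{eq:charge}
\|\nu_C-\gamma_C\|\leq2\,\err(C).
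\end{equation}

\vspace{0.2cm}
\noindent\emph{The terminals of a cell.} Fix an integer line and a state. For every dyadic interval $I$, including those shorter than $1$, we partition the hits of that state in $I$ into at most $r$ \emph{clusters}. If there is at most one hit, the partition is trivial. Otherwise we take the clusters of the two halves of $I$; if there are more than $r$ of them, we merge them all into one and call $I$ \emph{saturated}. Hence every cluster is a single hit or the set of all hits of that state in a saturated interval. Each merge decreases the number of clusters by at least $r$. Counted over all lines and states, there are therefore at most $\chi/r$ saturated intervals.

A hit on a side of $C$ is \emph{rounded} by moving it to the preceding point of the grid of that side, keeping its state. The list $Z_C$ has one terminal for each cluster of each side of $C$, namely its first hit, rounded. If $C$ contains the anchor, then $Z_C$ also has a nearest port with the state of the anchor. Let $G_C$ be the graph obtained from $T_C$ by contracting each cluster of a side of $C$ to a vertex. Two terminals are in the same class of $\pi_C$ when the clusters (or anchor) that they represent are connected in $G_C$. Since $T$ is connected, every component of $G_C$ contains a cluster or the anchor, so the components correspond to the classes.

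This defines a signature $\sigma_C=(\nu_C,Z_C,\pi_C)$. The boundary of the root has no hits, so its signature has charge zero and one terminal. In the steps below, a \emph{link} is a pair of opposite moves; it connects two ports of the same state and has excess zero. We write $s=s(C)$.

\vspace{0.2cm}
\noindent\emph{Case 1: $C$ is a leaf.} Choose the visits of $T$. The moves of $T$ meet $C$ in \emph{pieces}, each of which joins a boundary hit to another boundary hit or to a vertex at the center. Take a maximal set of pieces that forms a forest in $G_C$. It has at most $(4r+1)|Q|$ members, this being a bound on the number of clusters and central vertices. For each of them, put in $M$ the move between its rounded ends, leaving central vertices in place. Then, for each cluster, link consecutively along the side its terminal and the rounded ends of the chosen pieces that lie in the cluster. At most two links per chosen piece are needed, so $|M|\leq5(4r+1)|Q|\leq25r|Q|$. These moves and the visits provide all the connections of $G_C$, and so the step is valid.

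A cluster with one hit needs no links, and the links of a cluster coming from a saturated interval $I$ have length at most $2(|I|+s/m)$. To pass from the excess $\nu_0+\ex(M)$ to $\gamma_C$, it suffices to add the pieces that were not chosen and to undo the rounding of the others. By~(\ref{eq:charge}), the local cost is at most
\begin{equation}\label{eq:leaf}
\len(T_C)+O\bigl(s\chi(C)/m\bigr)+2\sum_I|I|+2\,\err(C),
\end{equation}
where $I$ ranges over the saturated intervals that define clusters of the sides of $C$.

\vspace{0.2cm}
\noindent\emph{Case 2: $C$ has children $C_1,\ldots,C_4$.} Choose the signatures $\sigma_{C_i}$. Now $M$ consists only of links. Consider a side of $C$ and a state. If the side is saturated, link consecutively its only terminal and the at most $2r$ terminals of its two halves, with total length at most $2s$. Otherwise each of its clusters is a cluster of a half, and we link the two terminals of that cluster, which are at distance at most $s/m$. If $C$ contains the anchor, link its terminals in $C$ and in the child, which are at distance at most $2s/m$. In total, $|M|\leq16r|Q|+2\leq 25r|Q|$.

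To check validity, follow a walk in $G_C$. It passes from a component of some $G_{C_i}$ to another such component in only two ways. It may go through a hit on a side shared by two children; both have the same clusters on that side, represented by the same ports. Or it may go through a cluster of a side of $C$, and then the terminals involved have been linked. Thus the classes of the children met by a component of $G_C$ are connected to each other and to all the terminals in $Z_C$ of that component, of which there is at least one. Hence the step is valid.

Since $\gamma_C=\sum_i\gamma_{C_i}$, inequality~(\ref{eq:charge}) bounds the local cost by
\begin{equation}\label{eq:inner}
2s\chi(C)/m+2\sum_I|I|+2\,\err(C)+2\sum_{i=1}^4\err(C_i),
\end{equation}
plus $4s/m$ if $C$ contains the anchor. Here $I$ ranges over the saturated sides of $C$, in all states.

\vspace{0.2cm}
\noindent\emph{The sum of the local costs.} This sum is an upper bound for $\val^*$. The terms $\len(T_C)$ in~(\ref{eq:leaf}) add up to at most $(1+\varepsilon)\opt$, and the terms due to the anchor to at most $16L/m\leq16\varepsilon\opt$.

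For the remaining terms, consider a vertical line $x=i$ that has hits, so that $0<i<L$; horizontal lines are symmetric. Fix $\beta$. This determines the dyadic intervals of the line, their errors, and which of them are saturated. For $s\in\{1,2,4,\ldots,L\}$, the line can contain a side of a cell of side length at least $s$ only if $s$ divides $i+\alpha$, which happens with probability $1/s$. It never contains a side of the root. An interval is a side of at most two cells, so
$$\mathbb{E}\sum_C s(C)\chi(C)\leq2H\chi\qquad\text{and}\qquad\mathbb{E}\sum_C\err(C)\leq2\cdot\frac{14(H+w)}{m}\,\chi .$$
The second inequality is Lemma~\ref{lem:codes}, applied to the hits of each line, state and direction.

Finally, a saturated interval $I$ appears in~(\ref{eq:leaf}) for at most two leaves and in~(\ref{eq:inner}) for at most two other cells. It appears only if its line contains a side of length at least $|I|$, which has probability at most $1/|I|$. Its expected contribution is therefore at most $8$, and all saturated intervals together contribute at most $8\chi/r$. By~(\ref{eq:m}) and the choice of $r$, the remaining terms have expected sum $O(\varepsilon\chi)=O(\varepsilon)\opt$.
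\end{proof}

We can now complete the proof of the main result.

\vspace{0.2cm}
\begin{proof}[Proof of Theorem~\ref{the:main}]
If $N$ is below a suitable constant or $\varepsilon<(\log\log N)^{-1/10}$, then $N$ is bounded by a function of $\varepsilon$ and we try all cycles. Otherwise we run the above algorithm, whose ratio is given by Lemmas~\ref{lem:euler}, \ref{lem:sound} and~\ref{lem:complete}.

In this case $H=O(\log N)$, $m=O(\varepsilon^{-1}\log N)$ and $w=\Theta(\log\log N)$. By Lemma~\ref{lem:codes}, the number of codes of a side is
$$2^{O(m/w^{1/5})}\log(2N)=N^{O((\log\log N)^{-1/10})}=N^{o(1)}.$$
There are $m^{O(r)}=N^{o(1)}$ choices for $Z$, $\pi$ and $M$. The charge of a signature is determined by its $8|Q|$ codes and its totals. If $\A$ is simple, the totals and the visits are unique. In general, there are at most $(2N+1)^{|Q|}$ choices of totals and $N^{O(1)}$ essentially different choices of visits in a leaf, since only the number of uses of each arc of $\A$ matters. Hence each cell has $N^{o(1)}$ signatures and steps if $\A$ is simple, and $N^{O(1)}$ otherwise.

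A step is evaluated by a connectivity test and $|Q|$ transportation problems on $O(m^2)$ points, in time polynomial in $\log N$. There are $O(N\log N)$ cells, so the final network has $N\log^{O(1)}N$ distinct arcs, and Lemma~\ref{lem:euler} applies within the stated time. This proves $(i)$ and $(ii)$. For the deterministic version, try all $L^2$ pairs $(\alpha,\beta)$.
\end{proof}

\begin{remark}
The function $f$ given by this proof grows very fast. However, the same count shows that the dynamic program runs in $(N/\varepsilon)^{O(1/\varepsilon)}$ time for all values of $N$ and $\varepsilon$.
\end{remark}

\section{Short alternating cycles with few crossings}\label{sec:crossings}

In this section $S$ consists of $n\geq2$ red and $n$ blue points, no three on a line, in their original positions. Theorem~\ref{the:crossings} follows from the deterministic version of Theorem~\ref{the:main} and the next lemma. The argument for termination is that of van Leeuwen and Schoone~\cite{LS} for untangling uncolored tours.

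\begin{lemma}\label{lem:untangle}
From a Hamiltonian alternating cycle on $S$ with at least $n$ crossings, a strictly shorter one with at most $n-1$ crossings can be computed in polynomial time.
\end{lemma}

\begin{proof}
Cut the edges of a cycle $T$ into pieces at their crossing points. A \emph{rerouting} of $T$ is a Hamiltonian alternating cycle drawn with polygonal edges that together use each piece exactly once, and at least one of which bends. Straightening its edges gives a strictly shorter cycle $T'$. A generic line meets at most as many edges of $T'$ as of $T$. Some generic line meets fewer, because it meets a bent edge more often than the segment that replaces it.

For each of the $O(n^2)$ ways of splitting $S$ by a line, count the edges with one endpoint on each side. The sum of these counts is $O(n^3)$, and it decreases from $T$ to $T'$. It therefore suffices to find a rerouting, in polynomial time, whenever $T$ has at least $n$ crossings. Orient $T$, and let the state of an edge be the color of its tail.

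\vspace{0.2cm}
\noindent\emph{Case 1: two edges with different states cross at a point $x$.} Let them be $p\to p'$ and $v\to v'$, with $p$ and $v'$ red. Reversing the part of $T$ between its two passages through $x$ gives a rerouting with the bichromatic edges $p\,x\,v$ and $p'\,x\,v'$.

\vspace{0.2cm}
In the remaining cases, the pieces and the visits form a connected balanced network $D$ with a single vertex at each crossing point. Every Euler circuit of $D$ gives a Hamiltonian alternating cycle with polygonal edges.

\vspace{0.2cm}
\noindent\emph{Case 2: at least three edges cross at one point $x$.} The passages through $x$ split $T$ into at least three closed walks. Exchanging two consecutive ones gives an Euler circuit that bends at $x$.

\vspace{0.2cm}
\noindent\emph{Case 3: every crossing point lies on exactly two edges.} At each crossing point make a \emph{switch}, that is, continue each incoming piece along the other edge. This decomposes $D$ into closed walks. Let $G$ be the connected multigraph that has these walks as vertices and the crossing points as edges. Undoing the switches along a spanning tree of $G$ merges the walks into one Euler circuit. If $G$ is not a tree, some switch remains and the circuit is a rerouting.

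If $G$ is a tree, then it has at least $n+1$ vertices, so one of the walks visits no red point. Being closed, it visits no blue point either, and thus it consists of moves in a single state. Reverse these moves. The network is still connected and balanced, and we take any Euler circuit of it. Let $e$ be an edge of $T$ that contains a reversed piece. The first piece of $e$ is not reversed, and the polygonal edge that starts with it cannot follow $e$ to its end. Hence it bends, and the circuit is a rerouting.
\end{proof}

The bound $n-1$ cannot be lowered: if $n$ consecutive red points and $n$ consecutive blue points are in convex position, then every Hamiltonian alternating cycle has at least $n-1$ crossings~\cite{KKY}.

\section{Open questions}\label{sec:open}

Lemma~\ref{lem:untangle} controls the total number of crossings, but not the number of crossings on each edge, and so it does not give the $1$-plane cycles of~\cite{CGGST}.

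\begin{problem}
Decide whether every set of $n$ red and $n$ blue points in general position has a $1$-plane Hamiltonian alternating cycle of length $O(\opt)$.
\end{problem}

Our codes are few because the sides of a cell are one-dimensional. In dimension $d$, describing a distribution on a facet with precision $1/m$ takes about $m^{d-1}$ bits, which is too many for polynomial time when $d\geq3$.

\begin{problem}
Determine whether shortest Hamiltonian alternating cycles admit a polynomial time approximation scheme in $\mathbb{R}^3$.
\end{problem}

Finally, the $o(1)$ term in Theorem~\ref{the:main} tends to zero very slowly.

\begin{problem}
Find a $(1+\varepsilon)$-approximation algorithm in the plane with running time $f(\varepsilon)\,n\log^{O(1)}n$.
\end{problem}

\end{document}
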